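\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Question}[Th]{Question}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\NA}{\mathrm{NA}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator*{\osc}{osc}

\title[Scalar-flat ALE metrics and stability]{A Yau--Tian--Donaldson correspondence for scalar-flat K\"ahler ALE metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an arbitrary K\"ahler class on a resolution of an isolated quotient singularity $\C^n/\Gamma$. We show that three conditions are equivalent: the class contains a scalar-flat K\"ahler ALE metric, it contains a K\"ahler ALE metric of nonnegative scalar curvature, and the Mabuchi energy is coercive on the potentials supported in any given compact set. For rational classes they are also equivalent to $\widehat K$-stability along the exceptional divisor. This gives a necessary and sufficient criterion in the existence question of Rollin--Singer.
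\end{abstract}

\maketitle

\section{Introduction}

On a compact manifold, Calabi's problem of finding constant scalar curvature K\"ahler (cscK) metrics is governed by the Mabuchi energy and by algebraic stability, as predicted by Yau, Tian and Donaldson. Chen--Cheng \cite{CC1,CC2} proved that coercivity of the Mabuchi energy gives a cscK metric, and the converse is due to Berman--Darvas--Lu \cite{BDL2}. The link with stability was made by Li \cite{Li} and Boucksom--Jonsson \cite{BJ2}, building on Berman--Boucksom--Jonsson \cite{BBJ}. Together these works give the following theorem (see Darvas--Zhang \cite{DZ} and Trusiani \cite{Tr} for other forms of the correspondence).

\begin{Th}\label{compact}
Let $(M,L)$ be a polarized projective manifold with discrete automorphism group. Then $c_1(L)$ contains a cscK metric if and only if the Mabuchi energy is coercive, and this holds if and only if $(M,L)$ is $\widehat K$-stable.
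\end{Th}

The simplest complete noncompact cscK metrics are the scalar-flat asymptotically locally Euclidean (ALE) ones. They are the local models in the gluing theorem of Arezzo--Pacard \cite{AP}. Rollin--Singer \cite[Question 6.1]{RS} posed the basic existence problem.

\begin{Question}\label{question}
Let $\Gamma\subset U(n)$ be a finite group acting freely on $\C^n\setminus\{0\}$, and let $X$ be a resolution of $\C^n/\Gamma$. Does $X$ carry a scalar-flat K\"ahler ALE metric?
\end{Question}

For crepant resolutions the problem reduces to a Monge--Amp\`ere equation, and it was solved by Kronheimer \cite{Kr} and Joyce \cite{Jo}. Other examples were found, explicitly or by gluing, by LeBrun \cite{Le}, Simanca \cite{Si}, Calderbank--Singer \cite{CS}, Lock--Viaclovsky \cite{LV} and, on orbifolds, Apostolov--Rollin \cite{AR}. For minimal surfaces Han--Viaclovsky \cite{HV} proved a compactness theorem under a non-collapsing assumption, and deduced existence for several families of groups. Uniqueness is studied by Yao \cite{Yao}. The purpose of this paper is to prove the analogue of Theorem \ref{compact}, which answers Question \ref{question} by a criterion for each K\"ahler class.

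Let $n\ge2$ and let $\Gamma$ be as above, possibly trivial. Let $\pi:X\to\C^n/\Gamma$ be a proper bimeromorphic morphism from a complex manifold which is an isomorphism outside a compact set. By Hein--R\u asdeaconu--\c Suvaina \cite{HRS}, the complex manifold underlying any K\"ahler ALE space of dimension at least three is of this form. Write $r=|z|$ and $\omega_e=\ddb r^2$. A K\"ahler metric $\omega$ on $X$ is \emph{ALE} if $|\nabla^j(\omega-\omega_e)|=O(r^{-\gamma-j})$ for some $\gamma>0$ and all $j\geq 0$.

The exceptional set of $\pi$ is a divisor $D=\sum D_i$, which we may assume nonempty. Every K\"ahler class has the form $\alpha=-2\pi\sum b_i[D_i]$ with $b_i>0$, and contains a metric $\omega_0$ equal to $\omega_e$ outside a compact set (Lemma \ref{reference}). For a compactly supported $\varphi$ with $\omega_\varphi=\omega_0+\ddb\varphi>0$, the Mabuchi energy and Aubin's functional are
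\begin{equation}\label{mabuchi}
\begin{aligned}
\M(\varphi)&=\int_X\log\frac{\omega_\varphi^n}{\omega_0^n}\,\omega_\varphi^n
-\sum_{j=0}^{n-1}\int_X\varphi\,\Ric(\omega_0)\wedge\omega_\varphi^j\wedge\omega_0^{n-1-j},\\
I(\varphi)&=\int_X\varphi\,(\omega_0^n-\omega_\varphi^n).
\end{aligned}
\end{equation}

To define stability, take a projective resolution of the singularities at infinity of $\mathbb P^n/\Gamma$, and on it an effective ample divisor $H$ whose support is the whole divisor at infinity. Gluing in $X$ gives a smooth compactification $\bar X$. We call $\alpha$ \emph{rational} if the $b_i$ are rational. In that case $L_k=kH-\sum b_iD_i$ is an ample $\mathbb Q$-divisor for large integers $k$.

Let $\mathcal E^{1,\NA}(\bar X,L_k)$ be the space of non-Archimedean potentials of finite energy \cite{BJ1}. Its elements are functions of a divisorial valuation $v$, and it is the completion of the space of ample test configurations. Let $\M^{\NA}$ be the sum of the entropy and Ricci terms of the non-Archimedean Mabuchi functional. Thus, as in \eqref{mabuchi}, the term containing the average scalar curvature is omitted. On a normal ample test configuration, $\M^{\NA}$ is a fixed positive multiple of the intersection number $K^{\log}_{\mathcal X/\mathbb P^1}\cdot\mathcal L^n$.

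\begin{Def}
The pair $(X,\alpha)$ is \emph{$\widehat K$-stable} if, for every $c>0$ and all sufficiently large $k$, we have $\M^{\NA}(\phi)>0$ for each nonzero $\phi\in\mathcal E^{1,\NA}(\bar X,L_k)$ such that
\begin{equation}\label{support}
-c\,v(D)\le\phi(v)\le0\quad\text{for all divisorial valuations }v.
\end{equation}
\end{Def}

Condition \eqref{support} says that the degeneration is trivial away from $D$.

\begin{Th}\label{main}
For a K\"ahler class $\alpha$ on $X$, the following are equivalent.
\begin{enumerate}
\item $\alpha$ contains a scalar-flat K\"ahler ALE metric.
\item $\alpha$ contains a K\"ahler ALE metric of nonnegative scalar curvature.
\item For every compact $K\subset X$ there are $\delta,C>0$ such that $\M(\varphi)\ge\delta I(\varphi)-C$ for all smooth K\"ahler potentials $\varphi$ supported in $K$.
\end{enumerate}
If $\alpha$ is rational, they are also equivalent to:
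\begin{enumerate}
\item[(4)] $(X,\alpha)$ is $\widehat K$-stable.
\end{enumerate}
\end{Th}

The constants in (3) may depend on $K$ in any way, so nothing is assumed at infinity. The implication from (2) to (1) is a K\"ahler counterpart of the fact that an asymptotically flat metric of nonnegative scalar curvature is conformal to a scalar-flat one (see \cite{CB}).

We use a noncompact version of Chen's continuity path \cite{Ch2}. For $s>0$ and $t\in[0,1]$ consider the coupled equations
\begin{equation}\label{path}
\begin{aligned}
\omega_\varphi^n&=e^{P+s\varphi}\omega_0^n,\\
\Delta_{\omega_\varphi}P&=t\,\tr_{\omega_\varphi}\Ric(\omega_0).
\end{aligned}
\end{equation}
They imply that the scalar curvature is
\begin{equation}\label{scalar}
S(\omega_\varphi)=(1-t)\tr_{\omega_\varphi}\Ric(\omega_0)+s(\tr_{\omega_\varphi}\omega_0-n).
\end{equation}
The proof of Theorem \ref{main} has the following steps.
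\begin{enumerate}
\item In Sections \ref{sec:integral}--\ref{sec:decay} we show that all solutions of \eqref{path} are uniformly close to $\omega_e$ outside one compact set. This is the main estimate. It requires no stability or non-collapsing assumption.
\item In Section \ref{sec:upper} we cut the solutions off and bound their Mabuchi energy from above, using convexity on $\bar X$.
\item In Section \ref{sec:lower} we show that (2) implies (3) and (4), and that each of (3) and (4) bounds the entropy of the solutions.
\item In Section \ref{sec:convergence} we solve \eqref{path} by degree theory and let $s\to0$.
\end{enumerate}

The idea behind the first step comes from Liu \cite{Liu}, who studied cscK metrics whose classes degenerate to the canonical class of a minimal model of general type. He controls their potentials by auxiliary Monge--Amp\`ere equations, following \cite{CC1}. He then identifies the limit as the singular K\"ahler--Einstein metric, because the Dirichlet energy of the Ricci potential is bounded by intersection numbers that tend to zero. An ALE space viewed at a large scale $R$ is a degeneration of the same kind: its class is $R^{-2}\alpha$, and the flat cone is the singular K\"ahler--Einstein metric. The difference is that we have no entropy bound at this stage. We replace it by \eqref{volume} and Lemma \ref{auxiliary}, which show that the region of uncontrolled density has small volume and little effect away from the vertex.

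We end with the limits of the result. As in Theorem \ref{compact}, condition (4) involves all potentials of finite energy, and we do not prove that test configurations alone suffice. The preprint \cite{BJ2} is used only for the necessity of (4). In dimension two we do not treat ALE spaces that arise from nontrivial deformations of $\C^2/\Gamma$.

\section{Reference metrics and integral estimates}\label{sec:integral}

Let $\Sigma\subset\C^n$ be the finite set of points over whose images $\pi$ is not an isomorphism. We identify tensors on $X\setminus D$ with $\Gamma$-invariant tensors on $\C^n\setminus\Sigma$. We write $\Delta_\varphi=\tr_{\omega_\varphi}\ddb$ and $\Delta_e=\tr_{\omega_e}\ddb$.

\begin{Lemma}\label{reference}
Let $\alpha$ be a K\"ahler class on $X$.
\begin{enumerate}
\item There are a K\"ahler metric $\omega_0\in\alpha$, a radius $R_0$ with $\Sigma\subset\{r<R_0\}$, and an invariant plurisubharmonic (psh) function $u_0$ on $\C^n$, equal to $r^2$ for $r\ge R_0$, such that on $X$
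\[
\ddb u_0=\omega_0+2\pi\sum b_i[D_i],\qquad b_i>0.
\]
\item Every K\"ahler ALE metric in $\alpha$ equals $\omega_0+\ddb\vartheta$, where $\vartheta$ is smooth and $|\nabla^j\vartheta|=O(r^{2-\gamma-j})$ for some $\gamma\in(0,1)$.
\item Given $N$, for all large $k$ the class $2\pi c_1(L_k)$ on $\bar X$ contains a K\"ahler metric $\bar\omega$ equal to $\omega_0$ on $\{r\le N\}$. Here the $b_i$ may be irrational.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) A K\"ahler form $\omega\in\alpha$ extends across $\Sigma$ as a closed positive current, so it has an invariant psh potential $U$ on $\C^n$. By the support theorem, $\ddb U=\omega+2\pi\sum b_i[D_i]$ on $X$, where $b_i\ge0$ and the $D_i$ are the exceptional prime divisors. The psh function $U$ is constant on each exceptional fibre. If this constant were finite, $U$ would be smooth and strictly psh near a compact analytic set of positive dimension, which is impossible. So $U=-\infty$ on the exceptional set. Hence this set is a divisor and all $b_i>0$. By the negativity lemma \cite[Lemma 3.39]{KM}, the $b_i$ depend only on $\alpha$.

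On an annulus surrounding $\Sigma$, a regularized maximum joins $U$ to $Ar^2-B$ for suitable $A,B$. Further out, a strictly convex increasing function of $\log r$ joins this to $r^2$ plus a constant. Subtracting that constant gives $u_0$.

(2) Let $U$ be a potential of the given metric. Then $U-u_0$ is smooth on $X$, since the $b_i$ agree. Let $U'$ be a smooth invariant function on $\C^n$ equal to $U-u_0$ near infinity. By weighted linear theory \cite{Ba}, there is an invariant $w$ with $\Delta_ew=\Delta_eU'$ and $|\nabla^jw|=O(r^{2-\gamma-j})$. The coefficients of $\ddb(U'-w)$ are harmonic and tend to zero, so $U'-w$ is pluriharmonic. Take $\vartheta=U-u_0-(U'-w)$.

(3) A positively curved metric on $H$ gives a psh exhaustion $w$ of $\C^n$, smooth and strictly psh away from $0$, such that $\ddb w$ extends as a K\"ahler form across $\bar X\setminus X$. We may assume $N>R_0$. Choose $N'>N$ with $\min_{r=N'}w>\max_{r=N}w$. For large $k$ and a suitable constant $B_k$, a regularized maximum on $\{N\le r\le N'\}$ joins $u_0$ to $kw-B_k$.
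\end{proof}

Choose $\Lambda$ with $-\Lambda\omega_0\le\Ric(\omega_0)\le\Lambda\omega_0$, and put $s_0=n(n+1)\Lambda+n$. We consider \eqref{path} for $(s,t)$ on the path
\[
\{(s_0,t):0\le t\le1\}\cup\{(s,1):0<s\le s_0\}.
\]
A \emph{solution} is a pair $(\varphi,P)$ of smooth functions, bounded with all their derivatives, such that $\omega_\varphi$ is uniformly equivalent to $\omega_0$ and $P\to0$ at infinity. Unless otherwise stated, constants do not depend on $(s,t)$ or on the solution.

Each solution satisfies
\begin{equation}\label{qualitative}
|P|+|\varphi|+|\nabla\varphi|+|\nabla^2\varphi|=O(r^{-2}),
\end{equation}
with a constant that does depend on it. Indeed, the Green function of a metric uniformly equivalent to $\omega_0$ is $O(\mathrm{dist}^{2-2n})$, so $P=O(r^{2-2n})$. The first equation can be written as $a^{i\bar j}\varphi_{i\bar j}-s\varphi=P$ with uniformly elliptic coefficients. A large multiple of $r^{-2}$ is a barrier for it near infinity, and Schauder estimates on unit balls give the rest.

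We compare volume forms with the flat one. Put
\[
\sigma=\log\frac{\omega_e^n}{\omega_0^n},\qquad G=P-t\sigma,\qquad u=u_0+\varphi,\qquad f=\frac{\omega_\varphi^n}{\omega_e^n}.
\]
The function $\sigma$ vanishes for $r\ge R_0$. It satisfies $\ddb\sigma=\Ric(\omega_0)+2\pi\sum a_i[D_i]$, where the $a_i$ are the discrepancies of $\pi$. Thus on $X\setminus D$
\begin{equation}\label{harmonic}
\Delta_\varphi G=0,\qquad \Delta_\varphi u=n,\qquad f=e^{G+s\varphi-(1-t)\sigma}.
\end{equation}
Since $e^{-p\sigma}\omega_e^n=e^{-(p-1)\sigma}\omega_0^n$, we have $e^{-\sigma}\in L^{p}_{\mathrm{loc}}(\C^n)$ for some $p>1$. The same then holds for $f$.

For $N\ge R_0$, the psh function
\[
\ell_N=\sum_{q\in\Sigma}\log\frac{|z-q|^2}{36N^2}
\]
is at most $-1$ on $\{r\le2N\}$. Near $D$, the Nullstellensatz shows that $|\ell_N|$ is comparable to $\big|\log|\xi|\big|$, where $\xi$ is a local equation of $D$. As $\ell_N$ decreases with $N$, there is $A$ independent of $N$ such that
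\begin{equation}\label{sigma}
|\sigma|\le A|\ell_N|\quad\text{on }\{r\le2N\}.
\end{equation}
We also fix cut-off functions $\zeta_N=\zeta(r/N)$ with values in $[0,1]$, equal to $1$ for $r\le N$ and to $0$ for $r\ge2N$.

The next lemma is our version of the integration by parts in \cite[Section 6]{Liu}. Fix a smooth even function $\theta:\mathbb R\to[0,1]$ that vanishes on $[-\frac12,\frac12]$ and equals $1$ outside $(-1,1)$.

\begin{Lemma}\label{flux}
There is $C$ such that, for all $\delta,\lambda>0$ and $N>R_0$,
\begin{align}
\int_{X\setminus D}|\partial\,\theta(G/\delta)|^2_{\omega_\varphi}\,\omega_\varphi^n&\le\frac C\delta,\label{energy}\\
\int_{\{r<N,\ G+\lambda u\,\ge\, 1+\max_{r=N}(G+\lambda u)\}}\omega_\varphi^n&\le\frac C\lambda.\label{volume}
\end{align}
\end{Lemma}

\begin{proof}
Let $\xi_i$ be the canonical section of $\mathcal O(D_i)$. Choose a Hermitian metric with $|\xi_i|=1$ for $r\ge R_0$, and let $\Theta_i$ be its curvature form. For $\kappa>0$ the compactly supported form $T_{i,\kappa}=\Theta_i+\ddb\log(|\xi_i|^2+\kappa)$ satisfies
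\[
T_{i,\kappa}\ge\frac{\kappa}{|\xi_i|^2+\kappa}\Theta_i,\qquad
\int_XT_{i,\kappa}\wedge\omega_\varphi^{n-1}=2\pi\,D_i\cdot\alpha^{n-1}.
\]
So, for a fixed solution and $\kappa\to0$, the negative part of $\tr_{\omega_\varphi}T_{i,\kappa}$ tends to zero in $L^1(\omega_\varphi^n)$. The $L^1$ norm of $\tr_{\omega_\varphi}T_{i,\kappa}$ therefore tends to $2\pi n\,D_i\cdot\alpha^{n-1}$.

Up to smooth functions, $G$ equals $-t\sum a_i\log|\xi_i|^2$ and $u$ equals $\sum b_i\log|\xi_i|^2$. Define $G_\kappa$ and $u_\kappa$ by replacing $|\xi_i|^2$ with $(|\xi_i|^2+\kappa)/(1+\kappa)$. These functions are smooth and agree with $G$ and $u$ for $r\ge R_0$. They satisfy
\[
\Delta_\varphi G_\kappa=-t\sum a_i\tr_{\omega_\varphi}T_{i,\kappa},\qquad
\Delta_\varphi u_\kappa=n+\sum b_i\tr_{\omega_\varphi}T_{i,\kappa}.
\]
Put $\Psi(x)=\int_0^x(\theta')^2$. Then $\Psi(G_\kappa/\delta)$ is bounded and has compact support, so
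\[
\int_X|\partial\,\theta(G_\kappa/\delta)|^2_{\omega_\varphi}\omega_\varphi^n
=-\frac1\delta\int_X\Psi(G_\kappa/\delta)\,\Delta_\varphi G_\kappa\,\omega_\varphi^n\le\frac{C+o(1)}\delta.
\]
Fatou's lemma gives \eqref{energy}.

Next let $w_\kappa=G_\kappa+\lambda u_\kappa-\max_{r=N}(G+\lambda u)$. Take now a smooth nondecreasing $\Psi$ that vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. Integrating by parts and using $b_i>0$, we get
\[
0\ge\int_{r<N}\Psi(w_\kappa)\Delta_\varphi w_\kappa\,\omega_\varphi^n\ge\lambda n\int_{r<N}\Psi(w_\kappa)\,\omega_\varphi^n-C-o(1).
\]
Letting $\kappa\to0$ gives \eqref{volume}.
\end{proof}

\section{Local estimates}\label{sec:local}

We recall three facts about the Dirichlet problem on a ball $B\subset\C^n$,
\begin{equation}\label{dirichlet}
(\ddb\rho)^n=g\,\omega_e^n,\qquad\rho|_{\partial B}=0,
\end{equation}
where $0\le g\in L^p(B)$ and $p>1$.
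\begin{itemize}
\item There is a continuous psh solution $\rho\le 0$, and $\sup|\rho|\le C(B,p)\|g\|_{L^p}^{1/n}$ (Ko\l odziej \cite{Ko}).
\item There are $a>0$ and $C$, depending only on $B$, such that $\int_B\exp(-a\rho/\|g\|_{L^1}^{1/n})\,\omega_e^n\le C$ whenever $g\neq0$ (\AA hag--Cegrell--Ko\l odziej--Pham--Zeriahi \cite{ACKPZ}).
\item Let $\omega$ be a K\"ahler metric on an open subset of $B$ on which $g\omega_e^n=1_\Omega\,\omega^n$, for a Borel set $\Omega$. Then $\Delta_\omega\rho\ge n1_\Omega$ there, in the sense of distributions. This is the mixed Monge--Amp\`ere inequality \cite{Di}.
\end{itemize}

The next lemma allows a pole of any fixed order in the density. Its proof is in the spirit of the relative estimates of Di Nezza--Lu \cite{DL}.

\begin{Lemma}\label{auxiliary}
Let $\ell:\bar B\to[-\infty,-1]$ be continuous and psh. Suppose that $g\le e^{-A\ell}$ in \eqref{dirichlet}, and put $m=\|g\|_{L^1}$. Then
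\[
\rho\ge C\big(m^{1/n}+m^{1/3n}\big)\ell,
\]
where $C$ depends only on $A$ and $B$.
\end{Lemma}

\begin{proof}
We may assume $m>0$. Put $\mu=2Am^{1/n}/a$ and $U=\{\rho<\mu\ell\}$. The closure of $U$ avoids $\partial B$ and the poles of $\ell$. On $U$ we have $g^2\le e^{-2A\rho/\mu}$, so $\|1_Ug\|_{L^2}\le C$. By interpolation, $\|1_Ug\|_{L^{3/2}}\le Cm^{1/3}$.

Let $\rho'$ solve \eqref{dirichlet} with density $1_Ug$. Then $|\rho'|\le Cm^{1/3n}$. We have $(\ddb\rho)^n\le(\ddb(\rho'+\mu\ell))^n$ on $U$ and $\rho\ge\rho'+\mu\ell$ off $U$. By the comparison principle, $\rho\ge\rho'+\mu\ell$ everywhere. The lemma follows since $\ell\le-1$.
\end{proof}

We also need an $\varepsilon$-regularity statement. It combines a theorem of Cheng--Xu with the local argument of Chen--Cheng \cite[Section 6]{CC1}.

\begin{Lemma}\label{regularity}
There is $\eta=\eta(n)>0$ with the following property. Let $s\ge0$, and let $\omega=\omega_e+\ddb\varphi$ be a smooth K\"ahler metric on $B(x,d)\subset\C^n$ with $\omega^n=e^{G+s\varphi}\omega_e^n$ and $\Delta_\omega G=0$. If
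\[
\beta:=d^{-2}\osc_{B(x,d)}\varphi+\sup_{B(x,d)}\big(|G|+s|\varphi|\big)\le\eta,
\]
then, for all $j\ge0$,
\[
|\nabla^j\ddb\varphi|(x)+|\nabla^jG|(x)\le C_j\,\beta\,\min(d,s^{-1/2})^{-j}.
\]
\end{Lemma}

\begin{proof}
Replacing $d$ by $\min(d,s^{-1/2})$ at most triples $\beta$. After rescaling, we may thus assume that the ball is the unit ball and that $s\le1$.

Cheng--Xu \cite[Theorems 1.3, 1.4 and Section 3]{CX} prove the following. Given $p<\infty$, a psh function on the unit ball that is sufficiently $C^0$-close to $|z|^2$, and whose Monge--Amp\`ere density is sufficiently close to $1$, is uniformly bounded in $W^{2,p}(B_{1/2})$. Fix a large $p=p(n)$ and choose $\eta$ accordingly. Then $\tr_{\omega_e}\omega$ and $\tr_\omega\omega_e\le C(\tr_{\omega_e}\omega)^{n-1}$ can both be taken bounded in $L^p(B_{1/2})$.

We have $\Ric(\omega)+\ddb G=s(\omega_e-\omega)\ge-\omega$. With norms and derivatives taken with respect to $\omega$, the Bochner formula gives
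\[
e^{-G/2}\Delta_\omega\big(e^{G/2}|\partial G|^2\big)\ge|G_{ij}+\tfrac12G_iG_j|^2+|G_{i\bar j}|^2-|\partial G|^2.
\]
Differentiating the Monge--Amp\`ere equation twice gives
\[
\Delta_\omega\tr_{\omega_e}\omega\ge\Delta_e(G+s\varphi)\ge-|G_{i\bar j}|\,\tr_{\omega_e}\omega-n.
\]
Since $\tr_{\omega_e}\omega\ge1$, the function $W=e^{G/2}|\partial G|^2+\tr_{\omega_e}\omega$ satisfies
\[
\Delta_\omega W\ge-C(\tr_{\omega_e}\omega)W.
\]

Let $q$ be the Sobolev conjugate of $2p/(p+1)$. By the H\"older and Sobolev inequalities, $\|h\|_{L^q}^2\le C\int|\partial h|^2_\omega\,\omega^n$ for $h$ compactly supported in $B_{1/2}$. For a cut-off function $\zeta$ and $m\ge1$, integration by parts therefore yields
\[
\|\zeta W^m\|_{L^q}\le Cm\,\|\zeta\|_{C^1}\|W^m\|_{L^{2p/(p-1)}(\operatorname{supp}\zeta)}.
\]
For large $p$ we have $q>2p/(p-1)$, and Moser iteration gives $\sup_{B_{1/4}}W\le C\|W\|_{L^1(B_{1/3})}$. The last norm is bounded, by the Caccioppoli inequality for $G$.

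Thus $\omega$ is uniformly equivalent to $\omega_e$ on $B_{1/4}$, and $G$ is uniformly Lipschitz there. The interior $C^{2,\gamma}$ estimate \cite{Wa} and Schauder theory bound all derivatives of $\omega$ on $B_{1/8}$. Finally, $G$ and $\psi=\varphi-\varphi(0)$ solve the linear equations $\Delta_\omega G=0$ and $a^{i\bar j}\psi_{i\bar j}-s\psi=G+s\varphi(0)$, whose coefficients are now controlled. This gives bounds that are linear in $\beta$.
\end{proof}

\section{Uniform decay of \texorpdfstring{$\ddb\varphi$}{the metric}}\label{sec:decay}

In this section we prove the main estimate.

\begin{Th}\label{decay}
There are $R_1>R_0$ and $C$ such that every solution satisfies
\begin{equation}\label{decayeq}
r^{-1}|\nabla\varphi|+|\ddb\varphi|+s|\varphi|+|P|\le Cr^{-2}\quad\text{for }r\ge R_1.
\end{equation}
All derivatives of $\ddb\varphi$ and $P$ are uniformly bounded there. Moreover,
\[
\bar\varphi=\zeta_{R_1}\cdot\Big(\varphi-\max_{r\le2R_1}\varphi\Big)
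\]
satisfies $\omega_{\bar\varphi}\ge\frac12\omega_0$ for $r\ge R_1$, and
\begin{equation}\label{logbound}
C\zeta_{R_1}\ell_{R_1}\le\bar\varphi\le0.
\end{equation}
\end{Th}

Call a radius $R\ge2R_0$ \emph{admissible} for a solution if
\begin{equation}\label{admissible}
|\ddb\varphi|_{\omega_e}+|G|\le\tfrac12(R/r)^{3/2}\quad\text{for }r\ge R.
\end{equation}
By \eqref{qualitative}, every solution has a least admissible radius. Our task is to bound it.

In the next three lemmas we rescale by an admissible $R$. That is, we use $z/R$ as coordinate, divide $\omega_0,u_0,\varphi$ by $R^2$, and multiply $s$ by $R^2$. We keep the same letters. Then \eqref{path}, \eqref{harmonic} and \eqref{sigma} are unchanged, and \eqref{admissible} holds with $R=1$. The radius $R_0$ becomes $r_0=R_0/R$, and the right-hand sides of \eqref{energy} and \eqref{volume} are multiplied by
\[
\varepsilon=R^{2-2n}.
\]
The rescaled $s$ can be any positive number. We write $B_L=\{r<L\}$ and $F=\log(\omega_\varphi^n/\omega_0^n)$.

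\begin{Lemma}\label{exterior}
For $r\ge3$ we have $r^{-1}|\nabla\varphi|+s|\varphi|+|G|\le C(r^{-3}+\varepsilon r^{-2})$.
\end{Lemma}

\begin{proof}
On $\{r\ge1\}$ the metric $\omega_\varphi$ is uniformly equivalent to $\omega_e$, and $s|\varphi|=|F-G|\le C$. Hardy's inequality along rays and \eqref{energy} give
\[
\int_{r>1}r^{-2}\theta(G/\delta)^2\,\omega_e^n\le C\varepsilon/\delta.
\]
Let $r=r(x)\ge2$. For every $\delta>0$, the set $\{|G|\ge\delta\}\cap B(x,r/2)$ then has Euclidean measure at most $C\varepsilon r^2/\delta$. So the mean of $|G|^{1/2}$ over this ball is at most $C(\varepsilon r^{2-2n})^{1/2}$. The local maximum principle \cite[Theorem 9.20]{GT} gives $|G|\le C\varepsilon r^{2-2n}$.

If $r(x)\ge1$, a complex line through $x$ orthogonal to $x$ stays in $\{r\ge r(x)\}$. We apply the Cauchy--Pompeiu formula on this line to $\partial\varphi/\partial z_i$, which tends to zero by \eqref{qualitative}. This gives
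\[
|\nabla\varphi|(x)\le C\int_0^\infty(r(x)^2+y^2)^{-3/4}dy\le C.
\]

Let $c$ be the value of $\varphi$ at a point of $\{r=1\}$, and put $\psi=\zeta_1c+(1-\zeta_1)\varphi$ on $\C^n$. The function $g=(\Delta_e-s)\psi$ is uniformly bounded for $r\le2$. For $r\ge2$ it equals $G+\Delta_e\varphi-F=G+O(|\ddb\varphi|^2)$. Hence
\[
|g|\le C(1+r)^{-3}+C\varepsilon(1+r)^{-2}.
\]
Since $\psi$ is bounded and $s>0$, we have $\psi=-\mathcal K_s*g$, where $\mathcal K_s>0$ is the fundamental solution of $s-\Delta_e$. By scaling,
\[
s\int\mathcal K_s=1,\qquad s\mathcal K_s\le Cr^{-2n},\qquad|\nabla\mathcal K_s|\le Cr^{1-2n},
\]
with $C$ independent of $s$. For $1<\nu<2n$ it follows that $s\mathcal K_s*(1+r)^{-\nu}\le C(1+r)^{-\nu}$ and $|\nabla\mathcal K_s|*(1+r)^{-\nu}\le C(1+r)^{1-\nu}$. We apply this with $\nu=2$ and $\nu=3$.
\end{proof}

\begin{Lemma}\label{barrier}
For $L\ge3$ we have $|G|+s|\varphi|+|\log f|\le C|\ell_L|$ on $B_L\setminus\Sigma$.
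\end{Lemma}

\begin{proof}
The functions $\pm G+(A+1)\ell_L$ are $\Delta_\varphi$-subharmonic. They tend to $-\infty$ at $\Sigma$ by \eqref{sigma}, and they are negative on $\partial B_L$. So $|G|\le(A+1)|\ell_L|$, and $|P|\le A'|\ell_L|$ with $A'=2A+1$.

The functions $\pm s\varphi+A'\ell_L$ also tend to $-\infty$ at $\Sigma$, and are at most $C$ on $\partial B_L$. At an interior maximum we have $\pm\ddb\varphi\le0$, hence $\pm(P+s\varphi)\le0$. The maximum value is then at most $|P|+A'\ell_L\le0$. This bounds $s|\varphi|$, and the bound on $\log f$ follows from \eqref{harmonic}.
\end{proof}

\begin{Lemma}\label{blowdown}
Consider a sequence of solutions, rescaled by admissible radii $R\to\infty$. On every compact subset of $\C^n\setminus\{0\}$, the quantities $\osc\varphi$, $\sup|G|$ and $\sup s|\varphi|$ tend to zero.
\end{Lemma}

\begin{proof}
Along the sequence $\varepsilon\to0$ and $r_0\to0$. By Lemma \ref{barrier}, $G$ and $\log f$ are eventually uniformly bounded on each compact subset of $\C^n\setminus\{0\}$.

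\emph{Step 1: $G\to0$ in Euclidean measure on each $B_L$.} Fix $L\ge3$ and $\delta,\kappa>0$, and put $h=\theta(G/\delta)$. Since $u$ is psh, the gradient bound on $\partial B_L$ bounds $\int_{B_L}\tr_{\omega_e}\omega_\varphi\,\omega_e^n$. By \eqref{energy},
\[
\int_{\kappa<r<L}|\nabla h|\,\omega_e^n\le C(\kappa,L)\Big(\int|\partial h|_{\omega_\varphi}^2\omega_\varphi^n\Big)^{1/2}\Big(\int_{B_L}\tr_{\omega_e}\omega_\varphi\,\omega_e^n\Big)^{1/2}\longrightarrow0.
\]
The proof of Lemma \ref{exterior} gave $|G|\le C\varepsilon$ on $\partial B_L$, so eventually $h=0$ there. Integrating along rays, we get $\int_{\kappa<r<L}h\,\omega_e^n\to0$.

\emph{Step 2: an upper bound on $\varphi$.} Fix a large $L$ and put $\delta=L^{-3}$. Let $c$ be the value of $\varphi$ at a point of $\partial B_L$, and let $\psi=\varphi-c$. By Lemma \ref{exterior}, eventually
\begin{equation}\label{boundary}
\max_{\partial B_L}|\psi|\le C_0/L,\qquad s|c|+\delta\le C_0\delta,
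\end{equation}
with $C_0$ independent of $L$. We take $L$ so large that $C_0\delta\le1$. By Step 1, the Euclidean measure of
\[
\Omega=B_L\cap\big(\{r\le r_0\}\cup\{|G|\ge\delta\}\big)
\]
tends to zero. On $B_L\setminus\Omega$ we have $|F-s\psi|\le C_0\delta$.

The function $w=u-c-r^2$ equals $\psi$ for $r\ge r_0$. It satisfies $\Delta_ew\ge-n$ everywhere, and $\Delta_ew\ge F$ for $r>r_0$ by the arithmetic-geometric mean inequality. So $\Delta_ew\ge-C_0\delta-n1_\Omega$ on $\{w>0\}\cap B_L$. The Green potential of $1_\Omega$ in $B_L$ tends to zero uniformly. By the maximum principle,
\begin{equation}\label{upper}
\psi\le2C_0/L+o(1)\quad\text{on }\{r_0\le r\le L\}.
\end{equation}

\emph{Step 3: a lower bound on $\varphi$.} Put $\Omega'=\Omega\cap\{\psi<0\}$. We claim that $\int_{\Omega'}\omega_\varphi^n\to0$. In the proof of this claim, constants may depend on $L$.

Fix $\lambda>0$. By \eqref{volume}, we have $G\le C-\lambda(u-c)$ on $B_L$ outside a set of $\omega_\varphi$-volume at most $C\varepsilon/\lambda$. At the points of $\Omega'$ outside this set, $s\varphi\le sc\le1$, so
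\[
f\le Ce^{-\lambda(u-c)}(1+e^{-\sigma}).
\]
The factor $1+e^{-\sigma}$ is uniformly bounded in $L^p(B_L)$ for some $p>1$. The psh functions $u-c$ are uniformly bounded on $\{L\le r\le2L\}$, so they form a relatively compact family in $L^1_{\mathrm{loc}}(B_{2L})$. By Skoda's uniform integrability theorem, we can fix $\lambda$ so small that the right-hand side is uniformly bounded in $L^{p'}(B_L)$ for some $p'>1$. Since $\varepsilon$ and the Euclidean measure of $\Omega$ tend to zero, the claim follows.

Let $\rho$ solve \eqref{dirichlet} on $B_L$ with $g=1_{\Omega'}f$. By the claim and Lemmas \ref{barrier} and \ref{auxiliary},
\begin{equation}\label{rho}
|\rho|\le o(1)\,|\ell_L|.
\end{equation}
On $\Omega'$ we have $\Delta_\varphi\psi\le n$. On the rest of $\{\psi<0\}\cap B_L$ we have $F\le C_0\delta$, and therefore
\[
\Delta_\varphi r^2=\tr_{\omega_\varphi}\omega_e\ge n-F\ge1,\qquad\Delta_\varphi\psi=n-\tr_{\omega_\varphi}\omega_e\le C_0\delta.
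\]
As $\Delta_\varphi\rho\ge n1_{\Omega'}$, the bounded function $\rho+C_0\delta r^2-\psi$ is $\Delta_\varphi$-subharmonic on $\{\psi<0\}\cap B_L\setminus\Sigma$. The points of $\Sigma$ do not affect the maximum principle, since we may add an arbitrarily small multiple of $\ell_L$. By \eqref{boundary} we obtain
\[
\psi\ge\rho-2C_0/L\quad\text{on }B_L\setminus\Sigma.
\]
With \eqref{upper} and \eqref{rho}, this gives $\limsup\osc_K\varphi\le4C_0/L$ for every compact $K\subset B_L\setminus\{0\}$. Since $L$ is arbitrary, $\osc_K\varphi\to0$.

\emph{Step 4: uniform convergence of $G$ and $s\varphi$.} Let $x$ range over a compact subset of $\C^n\setminus\{0\}$, and let $B=B(x,d)$ for a small fixed $d$. Fix $\delta\in(0,\frac12)$. Let $\rho$ now solve \eqref{dirichlet} on $B$ with $g=1_{\{|G|>\delta\}}f$. By Step 1 and the local bound on $f$, we have $\sup|\rho|\to0$.

The function $b=|z-x|^2+\varphi-\inf_B\varphi-\rho$ is at least $|z-x|^2$. It is $\Delta_\varphi$-superharmonic on $\{|G|>\delta\}$, and $b(x)\to0$. The maximum principle on the sets $\{\pm G>\delta\}\cap B$ gives
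\[
|G(x)|\le\delta+d^{-2}\sup_B|G|\cdot b(x)=\delta+o(1).
\]
Hence $G\to0$ locally uniformly.

Finally, since $\osc_B\varphi\to0$, each of the functions $\pm\varphi-\delta|z-x|^2$ eventually attains its maximum over $\bar B$ at an interior point $y$. There $\pm F(y)\le2n\delta$. So
\[
\pm s\varphi(x)\le\pm s\varphi(y)\le2n\delta+|G(y)|.
\]
As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Suppose that the least admissible radii $R$ of a sequence of solutions tend to infinity, and rescale by them. Apply Lemma \ref{regularity} on the balls $B(x,r(x)/2)$. By Lemma \ref{exterior}, there is a uniform $L$ such that
\begin{equation}\label{improved}
|\ddb\varphi|+|G|\le Cr^{-2}\le\tfrac12(2r)^{-3/2}\quad\text{for }r\ge L.
\end{equation}
By Lemma \ref{blowdown}, the left-hand side tends to zero uniformly on $\{\frac12\le r\le L\}$. So $R/2$ is eventually admissible, which is a contradiction.

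Thus a single radius $R$ is admissible for all solutions. Lemmas \ref{exterior} and \ref{regularity} then give \eqref{decayeq} and the bounds on higher derivatives, provided $R_1$ is large.

In the rescaled picture, let $c$ be the value of $\varphi$ at a point of $\partial B_3$. Since $\Delta_{\omega_0}\varphi\ge-n$, we have $\varphi-c\le C$ on $B_3$. By Stokes' theorem and the bounds on $\partial B_3$, the volume $\int_{B_3}\omega_\varphi^n$ is bounded. Let $\rho$ solve \eqref{dirichlet} on $B_3$ with $g=f$. Then $\rho-\varphi$ is $\Delta_\varphi$-subharmonic off $\Sigma$, so Lemmas \ref{barrier} and \ref{auxiliary} give
\[
\varphi-c\ge\rho-C\ge C'\ell_3\quad\text{on }B_3.
\]
Outside $B_3$, the gradient bound gives $|\varphi-c|\le C\log r$.

We return to the original scale. These bounds and \eqref{decayeq} give $|\ddb\bar\varphi|\le CR_1^{-2}\log R_1$ on $\{r\ge R_1\}$, with $C$ independent of $R_1$. Fix $R_1$ so large that this is at most $\frac12$. Then \eqref{logbound} follows, because $\ell_{R_1}\le\min(\ell_{3R},-1)$ on $\{r\le2R_1\}$.
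\end{proof}

\section{Uniform upper bound on the Mabuchi energy}\label{sec:upper}

Let $\bar\omega$ be a metric on $\bar X$ given by Lemma \ref{reference}(3). In this section and the next, $\omega_\psi=\bar\omega+\ddb\psi$. On the space $\mathcal E^1(\bar X,\bar\omega)$ of potentials of finite energy we have the functionals
\[
E(\psi)=\frac1{n+1}\sum_{j=0}^n\int_{\bar X}\psi\,\omega_\psi^j\wedge\bar\omega^{n-j},\qquad
E_\chi(\psi)=\sum_{j=0}^{n-1}\int_{\bar X}\psi\,\chi\wedge\omega_\psi^j\wedge\bar\omega^{n-1-j},
\]
where $\chi$ is a smooth closed $(1,1)$-form. We set
\[
\Ent(\psi)=\int_{\bar X}\log\frac{\omega_\psi^n}{\bar\omega^n}\,\omega_\psi^n\ge0,\qquad\M=\Ent-E_{\Ric(\bar\omega)}.
\]
This agrees with \eqref{mabuchi} for potentials supported where $\bar\omega=\omega_0$. The usual Mabuchi energy of $\bar X$ is $\M+\underline SE$, where $\underline S$ is the average scalar curvature. Since $E$ is affine along geodesics, $\M$ is convex along them, and it is lower semicontinuous for the metric $d_1$ \cite{BB,BDL1}. With $J(\psi)=\int\psi\,\bar\omega^n-E(\psi)$ we have the standard relations
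\begin{equation}\label{IJ}
J\le I\le(n+1)J,\qquad E_{\bar\omega}-nE=I-J\ge J/n.
\end{equation}

\begin{Lemma}\label{slope}
Let $\psi_0$ be a smooth K\"ahler potential and let $\psi_1\in\mathcal E^1$. Let $\dot\psi$ be the initial velocity of the geodesic $(\psi_\tau)_{0\le\tau\le1}$ between them. If $\chi\ge0$, then
\begin{align*}
E(\psi_1)-E(\psi_0)&=\int_{\bar X}\dot\psi\,\omega_{\psi_0}^n,\\
(\M+E_\chi)(\psi_1)-(\M+E_\chi)(\psi_0)&\ge\int_{\bar X}\dot\psi\,\big(\tr_{\omega_{\psi_0}}\chi-S(\omega_{\psi_0})\big)\,\omega_{\psi_0}^n.
\end{align*}
\end{Lemma}

\begin{proof}
For smooth $\psi_1$ this is the subslope inequality of Berman--Berndtsson \cite[Section 3]{BB}, together with the convexity of $E_\chi$ \cite{Ch1}.

In general, $\dot\psi=\inf_{\tau>0}(\psi_\tau-\psi_0)/\tau$ is monotone in $\psi_1$ and continuous along decreasing sequences. So the identity for $E$ extends to $\mathcal E^1$. Comparing two endpoints with their rooftop envelope then shows that $\psi_1\mapsto\dot\psi\in L^1(\omega_{\psi_0}^n)$ is Lipschitz for $d_1$. By \cite{BDL1}, $\psi_1$ is a $d_1$-limit of smooth K\"ahler potentials whose entropies converge to that of $\psi_1$. The inequality passes to this limit.
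\end{proof}

\begin{Th}\label{upperbound}
The potentials $\bar\varphi$ of Theorem \ref{decay} have the following properties.
\begin{enumerate}
\item If $s=s_0$, then $\Ent(\bar\varphi)\le C$.
\item If $t=1$, then $\M(\bar\varphi)\le C$ and $\Ent(\bar\varphi)\le C+C|E(\bar\varphi)|$.
\end{enumerate}
\end{Th}

\begin{proof}
Fix $\bar\omega$ equal to $\omega_0$ on $\{r\le3R_1\}$, and extend $\Ric(\omega_0)$ and $\bar\varphi$ by zero. Along our path, $\chi=(1-t)\Ric(\omega_0)+s\bar\omega$ is positive. By \eqref{scalar} and Theorem \ref{decay},
\begin{equation}\label{twisted}
S(\omega_{\bar\varphi})=\tr_{\omega_{\bar\varphi}}\chi-ns+h,
\end{equation}
where $h$ vanishes on $\{r\le R_1\}$ and is uniformly bounded with all its derivatives.

Apply Lemma \ref{slope} with $\psi_0=\bar\varphi$ and $\psi_1=0$. The geodesic lies above $\bar\varphi$ and is convex in $\tau$, so $0\le\dot\psi\le-\bar\varphi$. In particular $\dot\psi$ is uniformly bounded on the support of $h$. Therefore
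\[
(\M+E_\chi-nsE)(\bar\varphi)\le\int_{\bar X}\dot\psi\,h\,\omega_{\bar\varphi}^n\le C.
\]
By \eqref{IJ} this reads
\begin{equation}\label{twistedbound}
\Ent(\bar\varphi)-tE_{\Ric(\omega_0)}(\bar\varphi)+s(I-J)(\bar\varphi)\le C.
\end{equation}
Since $\sup\bar\varphi=0$, we have
\[
|E_{\Ric(\omega_0)}(\bar\varphi)|\le(n+1)\Lambda|E(\bar\varphi)|,\qquad(I-J)(\bar\varphi)\ge\tfrac1n|E(\bar\varphi)|-C.
\]
Now (1) follows from the choice of $s_0$, and (2) follows from $I-J\ge0$.
\end{proof}

\section{Lower bound on the Mabuchi energy and stability}\label{sec:lower}

We first show that nonnegative scalar curvature forces coercivity.

\begin{Th}\label{coercive}
Suppose that $\alpha$ contains a K\"ahler ALE metric $\omega$ with $S(\omega)\ge0$, and let $K\subset X$ be compact. If $\bar\omega=\omega_0$ on a sufficiently large compact set, there are $\delta,C>0$ such that
\[
\M(\psi)\ge-\delta E(\psi)-C
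\]
for all $\psi\in\mathcal E^1(\bar X,\bar\omega)$ that vanish outside $K$. In particular, (2) implies (3) in Theorem \ref{main}.
\end{Th}

We need a local perturbation lemma.

\begin{Lemma}\label{perturb}
For $\omega$ as above and every $N$, there is $\xi\in C_c^\infty(X)$ such that $S(\omega+\kappa\ddb\xi)>0$ on $\{r\le N\}$ for all small $\kappa>0$.
\end{Lemma}

\begin{proof}
Let $Z=\{S(\omega)=0\}\cap\{r\le N\}$. On $Z$ we have $dS=0$. So the linearization of the scalar curvature is there $-\mathbb L$, where $\mathbb L$ is the real part of the Lichnerowicz operator $\mathcal D^*\mathcal D$ and $\mathcal D=\bar\partial\nabla^{1,0}$. It suffices to find $\xi$ with $\mathbb L\xi<0$ on $Z$.

If there is none, the Hahn--Banach theorem gives a nonzero measure $\mu$ on $Z$ that annihilates $\mathbb L(C_c^\infty(X))$. As $\mathbb L$ is elliptic and formally self-adjoint, $\mu$ is a smooth compactly supported function with $\mathbb L\mu=0$. Integration by parts shows that $\nabla^{1,0}\mu$ is holomorphic. This vector field has compact support, so it vanishes. Hence $\mu=0$, a contradiction.
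\end{proof}

\begin{proof}[Proof of Theorem \ref{coercive}]
Every $\omega_0$-psh function that vanishes outside $K$ is bounded above by a constant $C_K$. Write $\omega=\omega_0+\ddb\vartheta$ as in Lemma \ref{reference}(2). For $N$ with $K\subset\{r<N\}$, put
\[
B=C_K+\max_{r\le2N}|\vartheta|,\qquad\vartheta_1=(1-\zeta_N)\vartheta-B\zeta_N.
\]
Since $B=o(N^2)$, we can fix $N$ so large that $\omega_0+\ddb\vartheta_1>0$.

By Lemma \ref{perturb}, after a small compactly supported change of $\vartheta$ we have $S(\omega)\ge\delta>0$ on $\{r\le2N\}$. We redefine $B$ and $\vartheta_1$ by the same formulas, and $\omega_0+\ddb\vartheta_1$ remains positive. Choose $N'>2N$ so large that $\zeta_{N'}\vartheta$ is a K\"ahler potential, and assume that $\bar\omega=\omega_0$ on $\{r\le3N'\}$.

Given $\psi$ as in the statement, set
\[
\psi_0=\zeta_{N'}\vartheta,\qquad\psi_1=\psi+\zeta_{N'}\vartheta_1.
\]
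Since $\vartheta_1$ is constant near $K$, we have $\psi_1\in\mathcal E^1$. The choice of $B$ gives $\psi_1\le\psi_0$, with equality outside $\{r\le2N\}$. The geodesic from $\psi_0$ to $\psi_1$ lies between these two functions. So $\dot\psi\le0$, and $\dot\psi=0$ outside $\{r\le2N\}$. Lemma \ref{slope} gives
\[
\M(\psi_1)-\M(\psi_0)\ge-\delta\int_{\bar X}\dot\psi\,\omega_{\psi_0}^n=\delta\big(E(\psi_0)-E(\psi_1)\big).
\]
The function $\psi_1-\psi$ is fixed, smooth, and constant near $K$. So $\M(\psi_1)-\M(\psi)$ and $E(\psi_1)-E(\psi)$ are bounded independently of $\psi$. This proves the inequality. Condition (3) follows, because $I(\psi)\le(n+1)(C-E(\psi))$ by \eqref{IJ} and $\psi\le C_K$.
\end{proof}

We turn to stability, and assume for now that $\alpha$ is rational. Following \cite{BBJ}, a psh ray $\Psi=(\psi_\tau)_{\tau\ge0}$ of linear growth has a non-Archimedean potential $\Psi^{\NA}$. Its value at $v$ is minus the generic Lelong number of $\Psi$ along the Gauss extension of $v$, and it is monotone in $\Psi$. We normalize the non-Archimedean functionals so that no constants appear in the following known results.

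\begin{Th}\label{rays}
Let $\bar\omega\in2\pi c_1(L_k)$ be a K\"ahler metric.
\begin{enumerate}
\item \textup{(Berman--Boucksom--Jonsson \cite[Section 6]{BBJ})} Every $\phi\in\mathcal E^{1,\NA}$ equals $\Psi^{\NA}$ for a unique maximal geodesic ray $\Psi$ starting at $0$. This ray dominates every finite energy psh ray of linear growth that starts at $0$ and has non-Archimedean potential at most $\phi$. It depends continuously on $\phi$ along decreasing sequences, and satisfies $E(\psi_\tau)=\tau E^{\NA}(\phi)$ and $\sup\psi_\tau=\tau\sup\phi$.
\item \textup{(Li \cite{Li})} A finite energy geodesic ray $\Psi$ from $0$ with $\lim_{\tau\to\infty}\M(\psi_\tau)/\tau<\infty$ is maximal, and this limit is at least $\M^{\NA}(\Psi^{\NA})$.
\item \textup{(Boucksom--Jonsson \cite{BJ2})} Every maximal geodesic ray $\Psi$ from $0$ satisfies $\lim_{\tau\to\infty}\M(\psi_\tau)/\tau=\M^{\NA}(\Psi^{\NA})$.
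\end{enumerate}
\end{Th}

Parts (2) and (3) are usually stated for $\M+\underline SE$. By part (1) the two forms are equivalent.

To localize these results we use the barriers
\[
\Xi_{a,N}=a\,\zeta_N\ell_N\le0,\qquad a>0.
\]
This function is psh on $\{r<N\}$, and its complex Hessian is $O(aN^{-2})$ elsewhere. So for large $N$ it is a compactly supported $\omega_0$-psh function. Since $\ell_N$ is comparable to the logarithm of an equation of $D$, its Lelong numbers satisfy
\begin{equation}\label{lelong}
C^{-1}a\,v(D)\le v(\Xi_{a,N})\le Ca\,v(D),
\end{equation}
with $C$ depending only on $X$.

\begin{Prop}\label{necessary}
Condition (2) of Theorem \ref{main} implies condition (4).
\end{Prop}

\begin{proof}
Given $c>0$, choose an $\omega_0$-psh barrier $\Xi=\Xi_{a,N}$ with $v(\Xi)\ge c\,v(D)$ for all $v$, and let $K$ be its support. For all large $k$, Lemma \ref{reference}(3) provides a metric $\bar\omega\in2\pi c_1(L_k)$ to which Theorem \ref{coercive} applies.

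Let $\phi\ne0$ satisfy \eqref{support}, and let $(\psi_\tau)$ be its maximal ray. Then $\psi_\tau\le0$. The ray is not identically zero, so $E^{\NA}(\phi)<0$. For $m>0$, the psh ray $\max(\Xi,-m\tau)$ has non-Archimedean potential
\[
\max(-v(\Xi),-m)\le\max(\phi(v),-m).
\]
So the maximal ray of $\max(\phi,-m)$ lies above $\Xi$. Letting $m\to\infty$ gives $\psi_\tau\ge\Xi$, and hence $\psi_\tau$ vanishes outside $K$. By Theorems \ref{coercive} and \ref{rays}(3),
\[
\M^{\NA}(\phi)\ge-\delta E^{\NA}(\phi)>0.\qedhere
\]
\end{proof}

\begin{Th}\label{entropy}
Suppose that condition (3) of Theorem \ref{main} holds, or that $\alpha$ is rational and condition (4) holds. Then $\Ent(\bar\varphi)\le C$ for all solutions.
\end{Th}

\begin{proof}
By Theorem \ref{upperbound}, it suffices to bound $|E(\bar\varphi)|$ when $t=1$, and we know that $\M(\bar\varphi)\le C$ in that case. Under condition (3), applied with $K=\{r\le2R_1\}$, we get $I(\bar\varphi)\le C$. By \eqref{IJ}, this bounds $|E(\bar\varphi)|$.

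Now assume (4). By \eqref{logbound}, there is an $\omega_0$-psh barrier $\Xi$ with $\Xi\le\bar\varphi$ for all solutions. Choose $c$ with $v(\Xi)\le c\,v(D)$ for all $v$. Then choose $k$ so large that the stability condition for $c$ applies, and that there is $\bar\omega\in2\pi c_1(L_k)$ equal to $\omega_0$ near the support of $\Xi$.

Suppose that $\tau_j=-E(\bar\varphi_j)\to\infty$ along a sequence of solutions with $t=1$. We construct a destabilizing ray as in Darvas--He \cite{DH} and \cite{CC2}. Let $(\psi^j_\tau)_{0\le\tau\le\tau_j}$ be the geodesic from $0$ to $\bar\varphi_j$. Then
\[
\Xi\le\psi^j_\tau\le0,\qquad E(\psi^j_\tau)=-\tau,\qquad\M(\psi^j_\tau)\le C\tau/\tau_j.
\]
For bounded $\tau$ these potentials have bounded energy and entropy, so they lie in a $d_1$-compact set \cite{BBEGZ,BDL1}. A subsequence therefore converges to a geodesic ray $\Psi$ with
\[
\Xi\le\psi_\tau\le0,\qquad E(\psi_\tau)=-\tau,\qquad\M(\psi_\tau)\le0.
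\]
By Theorem \ref{rays}(2) this ray is maximal, and $\phi=\Psi^{\NA}$ has $E^{\NA}(\phi)=-1$ and $\M^{\NA}(\phi)\le0$. Moreover $-v(\Xi)\le\phi(v)\le0$, so $\phi$ satisfies \eqref{support}. This contradicts (4).
\end{proof}

\section{Convergence}\label{sec:convergence}

We now finish the proof of Theorem \ref{main}. Clearly (1) implies (2). By Theorem \ref{coercive} and Proposition \ref{necessary}, (2) implies (3), and also (4) when $\alpha$ is rational. By Theorem \ref{entropy}, it remains to construct a scalar-flat metric when $\Ent(\bar\varphi)$ is uniformly bounded.

We use the following estimate of Chen--Cheng \cite[Section 3]{CC2}. On a compact K\"ahler manifold $(\bar X,\bar\omega)$, let $\psi$ be a smooth K\"ahler potential with $\sup\psi=0$ and $S(\omega_\psi)=\tr_{\omega_\psi}\chi+h$. Then $|\psi|\le C$ and $C^{-1}\bar\omega\le\omega_\psi\le C\bar\omega$, where $C$ depends only on $\bar\omega$ and on bounds for $\chi$, $h$ and $\Ent(\psi)$.

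This applies to \eqref{twisted}. The Krylov--Safonov estimate for the volume ratio, the $C^{2,\gamma}$ estimate \cite{Wa} and Schauder theory then bound all derivatives of $\bar\varphi$. Together with Theorem \ref{decay}, which also bounds $s\varphi$ on $\{r=R_1\}$, this gives for all solutions
\begin{equation}\label{final}
C^{-1}\omega_0\le\omega_\varphi\le C\omega_0,\qquad\|\ddb\varphi\|_{C^j(X)}+\|P\|_{C^j(X)}\le C_j.
\end{equation}

Next we show that solutions exist. Fix $s_1\in(0,s_0)$, and let $(s,t)$ range over the part of the path with $s\ge s_1$. Let $\mathcal B=C^{3,1/2}(X)$ be the space of functions with bounded H\"older norm. Since $\omega_0$ has bounded geometry, the theorem of Cheng--Yau \cite{CY} gives for each $P\in\mathcal B$ a unique $\varphi\in C^{5,1/2}(X)$ such that $\omega_\varphi^n=e^{P+s\varphi}\omega_0^n$ and $\omega_\varphi$ is uniformly equivalent to $\omega_0$. Their estimates are uniform on bounded subsets of $\mathcal B$, and $\varphi$ depends continuously on $(s,P)$ by the implicit function theorem.

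Let $\mathcal T_{s,t}(P)$ be the unique function $P'$ that tends to zero at infinity and solves
\[
\Delta_\varphi P'=t\,\tr_{\omega_\varphi}\Ric(\omega_0).
\]
For $P$ in a bounded set, $P'$ is bounded in $C^{5,1/2}(X)$ and $|P'|\le C(1+r)^{2-2n}$. So $\mathcal T_{s,t}$ is a compact homotopy of maps of $\mathcal B$, and $\mathcal T_{s_0,0}=0$. By elliptic regularity its fixed points are solutions of \eqref{path}, and they are bounded in $\mathcal B$ by \eqref{final}. The Leray--Schauder theorem \cite[Theorem 11.6]{GT} gives a solution at $(s_1,1)$.

Finally let $s_1\to0$. By \eqref{final} and \eqref{decayeq}, a subsequence of the functions $\varphi-\max_{r\le2R_1}\varphi$ converges in $C^\infty_{\mathrm{loc}}(X)$ to a K\"ahler potential $\varphi_\infty$. By \eqref{scalar}, the metric $\omega_{\varphi_\infty}\in\alpha$ is scalar-flat. So $F_\infty=\log(\omega_{\varphi_\infty}^n/\omega_e^n)$ is harmonic for this metric on $\{r>R_0\}$. By \eqref{decayeq},
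\[
r^{-1}|\nabla\varphi_\infty|+|F_\infty|\le Cr^{-2}\quad\text{for }r\ge R_1.
\]
Lemma \ref{regularity}, applied with $s=0$ on the balls $B(x,r(x)/2)$, gives
\[
|\nabla^j(\omega_{\varphi_\infty}-\omega_e)|=O(r^{-2-j})\quad\text{for all }j\ge0.
\]
Thus $\omega_{\varphi_\infty}$ is ALE, and Theorem \ref{main} is proved.\qed

\end{document}
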